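\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{prob}[theorem]{Problem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cK}{\mathcal K}
\newcommand{\mix}{t_{\mathrm{mix}}}
\newcommand{\rel}{t_{\mathrm{rel}}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Sensitivity for Cayley graphs of bounded degree]{On sensitivity of mixing times and cutoff for Cayley graphs of bounded degree}
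\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct bounded degree Cayley graphs $G_n=(V_n,E_n)$ for which multiplying the weight of one generator and its inverse by $1+o(1)$ increases the total variation mixing time by a factor of at least $(\log\log|V_n|)^{1-o(1)}$. The same increase can be obtained without weights, by adding a generator. We also construct bounded degree Cayley graphs on which the lazy simple random walk satisfies the product condition but has no pre-cutoff. Finally, we show that on such graphs an $o(1)$-perturbation can turn cutoff into failure of pre-cutoff, and vice versa. These results give negative answers to questions of Ding and Peres, of Ding, Lubetzky and Peres, and of Hermon and Peres.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a finite group, let $S$ be a symmetric generating set not containing the identity, and give the generators weights $c_g=c_{g^{-1}}>0$. At each step the lazy random walk on $\Cay(\Gamma,S)$ stays put with probability $1/2$. Otherwise its position is multiplied on the right by a generator, chosen with probability proportional to its weight. When all weights equal $1$ this is the lazy simple random walk (\textbf{LSRW}).

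Let $d(t)$ be the total variation distance between the law of the walk after $\lfloor t\rfloor$ steps and the uniform measure. Put $\mix(\eps):=\min\{t:d(t)\le\eps\}$ and $\mix:=\mix(1/4)$, and let $\rel$ be the inverse of the spectral gap. By \cite[Chapter 12]{LPW},
\begin{equation}\label{eq:rel}
(\rel-1)\log\tfrac1{2\eps}\le\mix(\eps)\le\big\lceil\rel\log\tfrac{|\Gamma|}{\eps}\big\rceil .
\end{equation}

Hermon and Peres \cite[Theorems 2 and 3]{HP} showed that on bounded degree graphs the order of $\mix$ can be changed by an $o(1)$-perturbation of the edge weights. They also showed that the product condition does not imply pre-cutoff, and that such a perturbation can create cutoff. Their graphs are far from homogeneous, since the walk is slowed down by a trap near a distinguished vertex. In \cite[\S1.4]{HP} they ask whether these phenomena can occur on vertex-transitive graphs of bounded degree. We show that all three occur on Cayley graphs.

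\subsection{Perturbations of edge weights}
An \textbf{$o(1)$-perturbation} of a sequence of graphs is a choice of edge weights in $[1,1+o(1)]$. Ours will always be weights on the generators, so they preserve transitivity. A sequence of graphs is \textbf{robust} if weights which are bounded above and below can change $\mix$ only by a bounded factor.

Ding and Peres \cite[Question 1.4]{DP} asked whether transitive graphs are robust. Hermon and Kozma \cite{HK} gave a negative answer using Cayley graphs of \emph{unbounded} degree, for which the mixing time changes by a factor of order at least $\log\log\log|\Gamma|$. To our knowledge the bounded degree case, posed in \cite{HP}, has remained open. Our first result settles it, with an exponentially larger factor than the one proved in \cite{HK}.

\begin{maintheorem}\label{thm:sens}
\begin{itemize}
\item[(a)] There exist bounded degree Cayley graphs $G_n=\Cay(\Gamma_n,S_n)$ with $|\Gamma_n|\to\infty$ and $\rel(G_n)=\Theta(\mix(G_n))$, generators $b_n\in S_n$, and numbers $\eta_n\to0$, with the following property. Giving $b_n^{\pm1}$ any weight $\lambda\in[1+\eta_n,2]$ increases the mixing time by a factor of at least $(\log\log|\Gamma_n|)^{1-o(1)}$, uniformly in $\lambda$.
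\item[(b)] There exist bounded degree Cayley graphs $\Cay(\Gamma_n',S_n')$ with $|\Gamma_n'|\to\infty$, and products $g_n$ of two elements of $S_n'$, such that
\[
\frac{\mix\big(\Cay(\Gamma_n',S_n'\cup\{g_n^{\pm1}\})\big)}{\mix\big(\Cay(\Gamma_n',S_n')\big)}\ge(\log\log|\Gamma_n'|)^{1-o(1)}.
\]
\end{itemize}
\end{maintheorem}

\begin{remark}
The two word metrics in part (b) differ by a factor of at most $2$. Thus the order of the mixing time is not a quasi-isometry invariant of bounded degree Cayley graphs.
\end{remark}

\begin{remark}\label{rem:gap}
A bounded perturbation changes $\rel$ by a bounded factor, so by \eqref{eq:rel} it changes $\mix$ by a factor of $O(\log|\Gamma|)$. Without transitivity the logarithmic factor is attained \cite[Theorem 3]{HP}. Theorem \ref{thm:sens} does not reach it.
\end{remark}

\subsection{Cutoff and pre-cutoff}
A sequence of walks has \textbf{cutoff} if $\mix^{(n)}(\eps)/\mix^{(n)}(1-\eps)\to1$ for every $\eps\in(0,1/2)$. It has \textbf{pre-cutoff} if the $\limsup$ of this ratio is bounded uniformly in $\eps$. The \textbf{product condition} is $\rel^{(n)}=o(\mix^{(n)})$. It is sufficient for cutoff for birth and death chains \cite{DLP}, for trees \cite{BHP}, and for abelian Cayley graphs of at most logarithmic degree \cite{BHS}.

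Ding, Lubetzky and Peres \cite[Question 5.2]{DLP} asked whether it is sufficient for LSRW on transitive graphs of bounded degree. Hermon and Peres asked whether for these graphs it at least implies pre-cutoff, and whether pre-cutoff is robust. The answer to each question is negative.

\begin{maintheorem}\label{thm:pre}
There exist bounded degree Cayley graphs whose LSRWs satisfy the product condition and do not have pre-cutoff. More precisely, for every $\eps\in(0,1/4]$ and all large $n$,
\[
\mix^{(n)}(\eps)\ge c\log(1/\eps)\,\mix^{(n)}\qquad\text{and}\qquad\mix^{(n)}(1-\eps)\le C\sqrt\eps\;\mix^{(n)},
\]
where $c,C>0$ are absolute constants.
\end{maintheorem}

\begin{maintheorem}\label{thm:cut}
There exist bounded degree Cayley graphs whose LSRWs have cutoff, while after some $o(1)$-perturbation the walks do not have pre-cutoff. There also exist bounded degree Cayley graphs whose LSRWs do not have pre-cutoff, while after some $o(1)$-perturbation the walks have cutoff. All of these sequences satisfy the product condition.
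\end{maintheorem}

\begin{remark}
Unlike the graphs of \cite[Theorem 2]{HP}, ours do not have large girth, and in Theorem \ref{thm:cut} it is the faster of the two walks which has cutoff. Our graphs are not expanders, so the conjecture that bounded degree transitive expanders have cutoff is unaffected.
\end{remark}

\subsection{Open problems}
\begin{prob}
Can a bounded perturbation change the mixing time of a bounded degree Cayley graph by a factor of order $\log|\Gamma|$, or at least by a power of $\log|\Gamma|$?
\end{prob}
\begin{prob}
Do Theorems \ref{thm:sens} and \ref{thm:pre} hold for solvable groups of bounded derived length?
\end{prob}

\subsection{Notation}
The letters $c,C$ denote positive absolute constants, whose values may change from line to line. We write $f\asymp g$ for $f=\Theta(g)$, and w.h.p.\ for ``with probability $1-o(1)$''. Limits are taken as $n\to\infty$, and $n$ is assumed large. The oscillation of a function $f$ on an interval $I$ is $\osc_If:=\sup_If-\inf_If$. Permutations act on the right.

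\section{Related Constructions}

The examples of \cite{DP,HP,HK} rest on the sensitivity of harmonic measure on a tree, which goes back to Lyons \cite{Lyons} and Benjamini \cite{Ben}. Hermon and Kozma make this mechanism transitive by running the interchange process on the graph containing the trap. Mixing is then governed by the last particle to reach a region where it is quickly randomized. We borrow this principle. It is close to the relation between lamplighter walks and cover times \cite{PR}, and we implement it in a permutational wreath product, as studied in \cite{BE,AV}. We also borrow from Kassabov \cite{Kas} the use of elementary matrices over a product ring to generate a large direct power as an expander.

In Pak's example \cite[Chapter 18]{LPW}, and in \cite[Theorem 2]{HP}, pre-cutoff fails because one rare event mixes the chain. The abelian counterexamples to cutoff in \cite{BHS}, whose degrees are superlogarithmic, use the same idea. A rare event is also behind Theorem \ref{thm:pre}, but with bounded degree it cannot be the use of a rare generator.

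Our construction uses no tree. Particles carry lamps, and a lamp is randomized while its particle is in a certain zone. One generator, $a$, moves all particles together, so their first coordinates are translates of one random walk $B$. Each particle also has a \emph{sheet} coordinate, which can advance by one unit whenever a clock, driven by a second generator $b$, completes a half turn. The number of half turns is concentrated, so sheets obey a sharp speed limit proportional to the weight $\lambda$ of $b$. There are so many particles that any prescribed trajectory within this limit is approximately followed by one of them. Mixing therefore reduces to a game, in which a player who knows $B$ chooses a $\lambda$-Lipschitz path $\psi$ so that $(B,\psi)$ avoids an obstacle. Increasing $\lambda$ helps the player, and so delays mixing.

Bounded degree imposes a constraint. Each step produces bounded entropy, so the number of particles is at most of the order of the mixing time. A cyclic coordinate which evolves on time scale $T$ normally has $\sqrt T$ values, and two such coordinates leave no room. We therefore let $b$ act on only one column out of every $k$. This shortens the clock by a factor of $\sqrt k$ and splits it into $k$ independent clocks. The splitting is harmless, because all of them obey the same speed limit.

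\section{The construction and its reduction to a game}\label{s:con}

\subsection{The graphs}
For a large integer $n$ put
\begin{equation}\label{eq:par}
\begin{gathered}
W:=\lceil e^n\rceil,\qquad\delta:=1/n,\qquad R:=n^4,\qquad q:=W^3,\\
k:=8Rq^2,\qquad w:=100nk2^W,\qquad u:=Rqw .
\end{gathered}
\end{equation}
The construction depends on an even integer $L\in[n/4,W^{1/4}]$ and on a nonempty closed set $\cK\subset(\R/L\Z)^2$, the \emph{obstacle}. Distances on this torus are taken in the supremum norm. Put $M:=100Lu$ and $Q:=LR$, and note that $k\mid M$. For $x\in\Z_M$ let $|x|$ be its distance from $0$.

\medskip
\emph{Step 1: Positions.} Let $F:=\Z_w\times\Z_Q$ and $\Omega:=\Z_M\times F$. We call the coordinates of $(x,y,j)\in\Omega$ the \emph{column}, the \emph{clock} and the \emph{sheet}. Since $|F|=Lu/q$ and $\log|F|\asymp\log|\Omega|\asymp W$,
\begin{equation}\label{eq:size}
|F|\log|F|\le CLu/W^2,\qquad|\Omega|\log|\Omega|\le CL^2u^2/W^2 .
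\end{equation}
The \emph{zone} is
\[
Z:=\big\{(x,y,j)\in\Omega:\ |x|>Lu,\ \dist\big((x/u,j/R),\cK\big)\le12\big\}.
\]

\emph{Step 2: Permutations.} Let $H$ be the group of permutations of $\Omega$ of the form $(x,v)\mapsto(x+z,v\gamma_x)$, where $z\in\Z_M$ and $\gamma_x\in\Sym(F)$ for each $x$. We use the following elements of $H$.
\begin{itemize}
\item $a$ maps $(x,y,j)$ to $(x+1,y,j)$.
\item $b$ maps $(x,y,j)$ to $(x,y+1,j)$ if $k\mid x$, and fixes all other points.
\item The \emph{swap} $\sigma$ changes only the sheet, and only when $k\mid x$ and $y\in\{0,w/2\}$. If $y=0$ it exchanges sheets $2i$ and $2i+1$, for all $i$. If $y=w/2$ it exchanges sheets $2i-1$ and $2i$, for all $i$.
\item The \emph{shuffles} are the elements of a set $\Sigma\subset\Sym(F)$, acting on the column $x=0$ only.
\end{itemize}
Kassabov \cite{Kas} proved that the symmetric groups have generating sets of bounded size whose Cayley graphs are expanders, with an absolute expansion constant. We let $\Sigma$ be such a set, symmetrized and with the identity removed.

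\medskip
\emph{Step 3: Lamps.} Choose a prime $p\in[|\Omega|,2|\Omega|]$ and an injection $\iota:Z\to\F_p$. Let $A:=\SL_3(\F_p)$ and $\Gamma:=A^\Omega\rtimes H$, with product
\[
(f,h)(f',h')=\big(\omega\mapsto f(\omega)f'(\omega h),\ hh'\big).
\]
Write $e_{ij}(\cdot)$, $i\ne j$, for the elementary matrices. The $24$ \emph{lamp generators} are the elements of $A^\Omega$ which equal the identity outside $Z$, and on $Z$ equal $e_{ij}(\pm1)$ or $\omega\mapsto e_{ij}(\pm\iota(\omega))$.

\medskip
Let $S$ consist of $a^{\pm1}$, $b^{\pm1}$, $\sigma$, the shuffles and the lamp generators. These elements are distinct, $|S|\le C$, and
\begin{equation}\label{eq:loglog}
\log\log|\Gamma|\asymp W .
\end{equation}
We give $b^{\pm1}$ weight $\lambda\in[1/2,2]$ and all other generators weight $1$. We write $d_\lambda$, $\mix^\lambda$ and $\rel^\lambda$ for the quantities associated with this walk. All estimates in this section are uniform in $\lambda$, $L$ and $\cK$. In our applications we prove that $d_\lambda(t)<1/2$ for some $t$, which shows in particular that $S$ generates $\Gamma$.

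\subsection{Preliminaries}
Start the walk at the identity. When it is at $(f,h)$, we say that the \emph{particle} $\omega\in\Omega$ is at position $\omega h$ and carries the lamp $f(\omega)$. A lamp can change only while its particle is in $Z$.

We generate each step as follows. First choose one of the five \emph{types} ($a$, $b$, swap, shuffle, lamp) with probability proportional to its total weight. Then choose a uniform generator of that type, and toss a fair coin to decide whether to apply it. The next lemma is proved in \S\ref{s:exp}.

\begin{lemma}\label{lem:exp}
There is an absolute constant $C_0$ for which the following hold.
\begin{itemize}
\item[(i)] A product of at least $C_0|F|\log|F|$ independent lazy $\Sigma$-steps, with arbitrary fixed permutations inserted among them, is within total variation distance $e^{-|F|}$ of uniform on $\Sym(F)$.
\item[(ii)] Condition on the types of the steps and on the trajectory of $h$. If every particle has been in $Z$ during at least $C_0|\Omega|\log|\Omega|$ lamp steps, then $f$ is within distance $e^{-|\Omega|}$ of uniform on $A^\Omega$.
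\end{itemize}
\end{lemma}

Let $D$ be the total weight of $S$. We perform the steps at the points of a Poisson process of rate $2Du^2$, and from now on ``time'' refers to this process. The \emph{skeleton} consists of the times and types of all steps, together with the outcomes of the steps of types $a$ and $b$.

Let $X_t\in\Z$ be the net number of applications of $a$ by time $t$, and put $B_t:=X_t/u$. Then $X$ jumps in each direction at rate $u^2$, so $B_t$ has variance $2t$. The particles which start in column $\xi$ form the \emph{fibre} $\xi$. At time $t$ they are all in column $\xi+X_t$. For $\gamma\in\R$,
\[
\exp\big(\gamma B_t-t\Phi(\gamma)\big)\ \text{ is a martingale, where }\ \Phi(\gamma):=2u^2\big(\cosh(\gamma/u)-1\big).
\]
For bounded $\gamma$ we have $\Phi(\gamma)=\gamma^2(1+O(u^{-2}))$. Since $\Phi(\gamma)\le2\gamma^2$ for $|\gamma|\le u$, Doob's inequality gives
\begin{equation}\label{eq:gauss}
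\PP\Big[\sup_{t\le s}|B_t|\ge x\Big]\le2e^{-x^2/(8s)}\qquad(0\le x\le4us).
\end{equation}

Call $r\in\Z_k$ \emph{active} at time $t$ if $k\mid r+X_t$. Let $Y^r_t\in\Z_w$ be the net number of applications of $b$ by time $t$ which were made while $r$ was active. A \emph{track} is a pair $(r,\theta)\in\Z_k\times\Z_w$. A swap step at time $t$ \emph{touches} this track if $r$ is active and $\theta+Y^r_t\in\{0,w/2\}$. We divide the steps touching a track into \emph{runs}, which are the maximal blocks of consecutive such steps with the same value of $\theta+Y_t^r$. Runs are determined by the skeleton.

Consider a particle of fibre $\xi$ during a time interval in which it avoids column $0$, and let $r=\xi\bmod k$. Its clock equals $\theta+Y^r_t$ for a fixed $\theta$, and we say that it \emph{follows} the track $(r,\theta)$. Lift its sheet to an integer $J_t$. Then $J$ changes only at steps which touch this track, and during one run it stays within one pair of adjacent integers. Consecutive runs use the two different perfect matchings of $\Z$ into such pairs.

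We call the intervals $(i,i+1]$, for integers $0\le i<W$, \emph{windows}. Put
\[
v_+:=(1+\delta)\lambda,\qquad v_-:=(1-2\delta)\lambda .
\]
The following lemma is proved in \S\ref{s:reg}.

\begin{lemma}\label{lem:reg}
W.h.p.\ the skeleton is \emph{regular}, meaning that:
\begin{itemize}
\item[(R1)] In every interval of length $n^{-2}$ in $[0,W]$, the oscillation of $B$ is at most $1$ and there are at least $u^2/n^2$ lamp steps.
\item[(R2)] For every track, at most $v_+R$ runs begin in each window.
\item[(R3)] At least $w/4$ of the tracks $(0,\theta)$ with $0\le\theta<w/2$ are \emph{punctual}: at least $(1-\delta)\lambda R$ of their runs begin in each window.
\end{itemize}
\end{lemma}

\subsection{The game}

\begin{definition}
An \emph{escape route} on $[0,T]$ is a $v_-$-Lipschitz function $\psi:[0,T]\to\R$ such that $\dist((B_t,\psi(t)),\cK)>15$ for all $t\le T$.

A compact time interval $I$ is \emph{fatal} if $\osc_IB\le4L$ and, for every $z\in\R$ and every $v_+$-Lipschitz $\psi:I\to\R$, there is $t\in I$ with $\dist((z+B_t,\psi(t)),\cK)\le1$.
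\end{definition}

Let $P_{\rm esc}(T)$ be the probability that there is an escape route on $[0,T]$. Let $P_{\rm fat}(T)$ be the probability that $[0,T]$ contains a fatal interval.

\begin{proposition}\label{prop:low}
Let $1\le T\le W/n^7$. With probability at least $P_{\rm esc}(T)-o(1)$, some lamp equals the identity throughout the first $u^2T$ steps. Consequently,
\[
d_\lambda(u^2T)\ge P_{\rm esc}(T)-o(1).
\]
\end{proposition}

\begin{proposition}\label{prop:up}
There is an absolute constant $C_1$ such that for $L^2\le T\le W/4$,
\[
d_\lambda(C_1u^2T)\le1-\tfrac45P_{\rm fat}(T)^2+CL^2/T+o(1).
\]
\end{proposition}

\subsection{Proof of Proposition \ref{prop:low}}
Under the uniform measure, the probability that some lamp is the identity is at most $|\Omega|/|A|=o(1)$. W.h.p.\ at least $u^2T$ steps are made by time $T$. It therefore suffices to show that, with probability at least $P_{\rm esc}(T)-o(1)$, some particle of fibre $0$ avoids $Z$ during $[0,T]$.

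Read $X$ modulo $M$. Let $\alpha_1:=0$, let $\beta_i$ be the first time after $\alpha_i$ at which $|X|=Lu$, and let $\alpha_{i+1}$ be the first time after $\beta_i$ at which $X=0$. During $[\alpha_i,\beta_i]$ no particle of fibre $0$ is in $Z$. During the \emph{$i$-th excursion} $[\beta_i,\alpha_{i+1})\cap[0,T]$ this fibre is not shuffled.

While $X=0$, shuffle steps occur at rate at least $2u^2$. Jumps after which $X$ reaches distance $Lu$ before returning occur at rate $2u^2/(Lu)$. Hence, by \eqref{eq:size}, the probability that fibre $0$ receives fewer than $C_0|F|\log|F|$ shuffle steps during $[\alpha_i,\beta_i]$ is at most $C/W^2$. W.h.p.\ this happens for no $i\le W$.

Condition on a regular skeleton which has this property and admits an escape route $\psi$. Extend $\psi$ by a constant beyond $T$. Let $N$ be the number of $i$ with $\beta_i\le T$. By (R1), $N\le n^2T$. If the $i$-th excursion meets $\nu_i$ windows, then
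\begin{equation}\label{eq:budget}
\sum_{i\le N}3R\nu_i\le3R(T+2N)\le9W/n .
\end{equation}
Let $U_i$ be the set of $v\in F$ such that a particle of fibre $0$ whose $F$-coordinate at time $\beta_i$ is $v$ avoids $Z$ during the $i$-th excursion. Given the skeleton, $U_i$ depends only on the coins of the swap steps.

\medskip
\emph{The sets $U_i$ are large.} Put $\psi_m:=\lfloor R\psi(m)\rfloor$. Fix a punctual track. Consider the particle which follows it from time $\beta_i$, starting on sheet $J=\psi_{m_0+1}$, where $\beta_i\in(m_0,m_0+1]$. Call this particle \emph{obedient} if the following holds for every run which ends during the excursion: when the run ends in the window $(m,m+1]$, it leaves $J$ at the member of the current pair which is closer to $\psi_{m+1}$.

Suppose the particle is obedient. Since the matchings alternate, each run ending in $(m,m+1]$, except possibly the first, moves $J$ one step toward $\psi_{m+1}$, until this value is reached. No run moves it away. The number of runs ending in a window is at least
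\[
(1-\delta)\lambda R-1\ge v_-R+2\ge|\psi_{m+1}-\psi_m|+1 .
\]
By induction, the target $\psi_{m+1}$ is reached in every window which ends during the excursion. Hence for $t\in(m,m+1]$ in the excursion, $J_t$ is within $1$ of a number between $\psi_m$ and $\psi_{m+1}$. It follows that $|J_t/R-\psi(t)|\le3$, so the particle avoids $Z$.

Given all earlier coins, the last coin of a run makes $J$ uniform on the current pair. By (R2), at most $3R$ runs end in each window. So the particle is obedient with probability at least $2^{-3R\nu_i}$. The tracks $(0,\theta)$, $0\le\theta<w/2$, are touched by disjoint sets of steps, so these events are independent for different tracks. By (R3) and Chebyshev's inequality, $|U_i|\ge2^{-3R\nu_i}w/8$ except with probability $16\cdot2^{3R\nu_i}/w$. By \eqref{eq:budget} and $w\ge2^W$, w.h.p.\ this bound holds for all $i\le N$. In that case
\begin{equation}\label{eq:mean}
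\mu:=|F|\prod_{i\le N}\frac{|U_i|}{|F|}\ge2^W\,2^{-9W/n}\,(8Q)^{-N}\longrightarrow\infty,
\end{equation}
because $N\le W/n^5$ and $\log(8Q)\le n$.

\medskip
\emph{Some particle survives all excursions.} Condition also on swap coins for which \eqref{eq:mean} holds. Let $\Pi_i\in\Sym(F)$ record the $F$-coordinates of the particles of fibre $0$ at time $\beta_i$. By Lemma \ref{lem:exp}(i), the law of $(\Pi_1,\dots,\Pi_N)$ is within $Ne^{-|F|}=o(1)$ of that of independent uniform permutations.

For independent uniform permutations, the number of $v$ with $v\Pi_i\in U_i$ for all $i$ has mean $\mu$. The events for two different $v$ are negatively correlated, so its variance is at most $\mu$. By \eqref{eq:mean} this number is positive w.h.p. \qed

\subsection{Proof of Proposition \ref{prop:up}}
Let $E$ be the event, determined by the skeleton, that the following three conditions hold.
\begin{itemize}
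\item[(1)] The skeleton is regular.
\item[(2)] Every fibre receives at least $C_0|F|\log|F|$ shuffle steps by time $T$.
\item[(3)] There are fatal intervals in $[0,T]$ and in $[2T,3T]$ whose left endpoints $\tau,\tau'$ satisfy $|X_\tau-X_{\tau'}|>(10L+2)u$ in $\Z_M$.
\end{itemize}

\emph{The probability of $E$.} For (2) we use the blanket time theorem of Ding, Lee and Peres \cite{DLeeP}. For simple random walk on the $M$-cycle, it states that the first step $j\ge1$ by which every vertex has been visited at least $j/(2M)$ times has expectation at most $CM^2$. This step is no earlier than the cover time, which w.h.p.\ exceeds $M^2/n$. Also, $X$ makes at least $u^2T$ jumps by time $T$ w.h.p. So, except with probability $CL^2/T+o(1)$, every site of $\Z_M$ is visited at least $M/(2n)$ times by time $T$. Each visit independently contains a shuffle step with probability at least $1/2$. By a Chernoff bound and \eqref{eq:size}, condition (2) fails with probability at most $CL^2/T+o(1)$.

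Whether an interval is fatal depends only on the increments of $B$ in it. In each of the two periods in (3), choose a fatal interval, if there is one, by a rule which depends only on the increments in that period. The increment $X_{2T}-X_T$ is independent of both periods, and modulo $M$ it is within $Ce^{-cT/L^2}$ of uniform. As $M=100Lu$, we obtain
\begin{equation}\label{eq:E}
\PP[E]\ge\tfrac45P_{\rm fat}(T)^2-CL^2/T-o(1).
\end{equation}

\emph{On $E$ every particle visits the zone.} Fix a particle, in fibre $\xi$ say. By (3), one of the two fatal intervals, which we write as $I=[\tau,\tau_1]$, satisfies $|\xi+X_\tau|>(5L+1)u$. By (R1), the particle stays in the columns $|x|>Lu$ throughout $I':=[\tau,\tau_1+n^{-2}]$. In particular it follows a single track during $I'$. By (R2), for $s,t\in I'$,
\begin{equation}\label{eq:speed}
\frac{|J_t-J_s|}R\le v_+(|t-s|+2)+\frac1R\le v_+|t-s|+5 .
\end{equation}
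Thus the $v_+$-Lipschitz function $\psi(t):=\sup_{s\in I}(J_s/R-v_+|t-s|)$ is within $5$ of $J_t/R$ on $I$. Since $I$ is fatal, there is $t\in I$ with $\dist((\xi/u+B_t,\psi(t)),\cK)\le1$. By (R1) and \eqref{eq:speed}, the particle is in $Z$ throughout $[t,t+n^{-2}]$. This interval contains at least $u^2/n^2$ lamp steps, which by \eqref{eq:size} is more than $C_0|\Omega|\log|\Omega|$. Note that this conclusion holds for all outcomes of the swap and shuffle steps.

\medskip
\emph{Conclusion.} Let $j:=\lceil10Du^2T\rceil$. W.h.p.\ the $j$-th step is made after time $4T$. Condition on a skeleton in $E$ for which this holds, and on the swap coins. Each shuffle step acts on a single fibre. So after $j$ steps the $M$ permutations $\gamma_x$ are independent, and by Lemma \ref{lem:exp}(i) each is within $e^{-|F|}$ of uniform. Given the whole trajectory of $h$, the lamps are within $e^{-|\Omega|}$ of uniform, by Lemma \ref{lem:exp}(ii).

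Let $\Gamma_0$ be the kernel of the projection $\Gamma\to\Z_M$. We have shown that the law of the walk after $j$ steps is within $o(1)$ of a mixture in which a $\Gamma_0$-invariant measure has weight at least $\PP[E]-o(1)$. Further steps preserve $\Gamma_0$-invariance. The distance of an invariant measure from uniform equals that of its projection to $\Z_M$, which after $j$ more steps is at most $Ce^{-cT/L^2}$. Hence $d_\lambda(2j)\le1-\PP[E]+Ce^{-cT/L^2}+o(1)$, and \eqref{eq:E} completes the proof. \qed

\section{Proof of Theorem \ref{thm:sens}}

\subsection{Preliminaries}
We need the following confinement estimates, which are proved in \S\ref{s:ball}.

\begin{fact}\label{fact:ball}
Let $\ell\ge1$, $s>0$ and $1/n\le\eps\le1/10$.
\begin{itemize}
\item[(i)] If $|x|\le\ell/4$, then $\PP[\,|x+B_t|<\ell/2\text{ for all }t\le s]\ge\frac12e^{-\pi^2s/\ell^2}$.
\item[(ii)] $\PP[\osc_{[0,s]}B\le\ell]\le C\eps^{-2}e^{-(1-7\eps)\pi^2s/\ell^2}$.
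\end{itemize}
\end{fact}

Take $\eta:=n^{-1/2}$ and $L:=2\lceil\exp(n^{2/3})\rceil$. Then $L=W^{o(1)}$, while $L^{c\eta}$ grows faster than any power of $n$. Let $m$ be the least positive even integer with $\pi^2m^2\ge(2+\eta)L\log L$, and put $\ell:=L/m$. Thus
\begin{equation}\label{eq:tune}
\frac{\pi^2L}{2\ell^2}=\Big(1+\frac\eta2\Big)\log L+o(1).
\end{equation}
The obstacle is
\begin{multline*}
\cK:=\big\{(x,z):x\in\ell\Z,\ \dist(z,\tfrac L2\Z)\ge20\big\}\\
\cup\ \big(\{0\}\times[-20,20]\big)\ \cup\ \big(\{\tfrac L2\}\times[\tfrac L2-20,\tfrac L2+20]\big).
\end{multline*}
It consists of $m$ parallel fences with doors around $z=0$ and $z=L/2$. The first door is closed in the fence $x=0$, and the second is closed in the fence $x=L/2$. The player must change doors on the time scale $L^2$, and can do so only while $B$ stays between two fences. By \eqref{eq:tune}, speed $1$ is just too slow for such opportunities to arise.

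\subsection{Proof of part (a)}
\emph{The unperturbed walk.} Let $\lambda=1$ and $T:=C_2L^2$, where $C_2$ is a large constant. Call a time interval \emph{quiet} if its length is at least $(L/2-40)/v_+$ and the oscillation of $B$ on it is at most $\ell$.

Put $\eps:=\eta/40$, which is much larger than $\delta$. A quiet interval contains an interval of length $(1-\eps)L/2$ which starts at a multiple of $\eps L/4$. By Fact \ref{fact:ball}(ii) and \eqref{eq:tune}, the probability that $[0,T]$ contains a quiet interval is at most
\[
\frac{CC_2L}{\eps}\cdot\eps^{-2}L^{-(1-8\eps)(1+\eta/2)}\le CC_2\,\eps^{-3}L^{-\eta/4}=o(1).
\]

Let $\tau$ be the first time at which $|B|=L$. We claim that $[0,\tau]$ is fatal if it contains no quiet interval. Suppose that $\psi$ is $v_+$-Lipschitz and that $(z+B,\psi)$ stays at distance more than $1$ from $\cK$ on $[0,\tau]$. At some time $z+B$ is within $1$ of $L\Z$, and then $\psi$ is within $20$ of $L/2+L\Z$. At another time $z+B$ is within $1$ of $L/2+L\Z$, and then $\psi$ is within $20$ of $L\Z$. Between these times there is an interval of length at least $(L/2-40)/v_+$ on which $\dist(\psi,\frac L2\Z)\ge20$. On this interval $z+B$ keeps distance more than $1$ from $\ell\Z$, so the interval is quiet. This proves the claim.

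Since $\EE\tau=L^2/2$, we get $P_{\rm fat}(T)\ge1-1/C_2-o(1)$. For $C_2$ large enough, Proposition \ref{prop:up} gives
\begin{equation}\label{eq:fast}
d_1(CL^2u^2)\le0.23+o(1).
\end{equation}
Projecting to $\Z_M$ gives $\rel^1\ge cM^2$. By \eqref{eq:rel}, we conclude that $\mix^1\asymp\rel^1\asymp L^2u^2$.

\medskip
\emph{The perturbed walk.} Let $\lambda\in[1+\eta,2]$ and $T:=W/n^7$. Cover $[0,T]$ by consecutive blocks of length $L^2/n^2$. There are at most $W$ of them. By \eqref{eq:gauss}, w.h.p.\ the oscillation of $B$ on each block is at most $L/20$.

A \emph{passage} is a time interval of length $L/(2v_-)$ during which $\dist(B,\ell\Z)\ge16$. We claim that w.h.p.\ every block contains a passage. From any starting point, after time $\ell^2$ the process $B$ is within $\ell/8$ of a midpoint between two fences with probability at least $c$. By Fact \ref{fact:ball}(i) and \eqref{eq:tune}, a passage then follows with probability at least
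\[
\frac12\exp\Big(-\frac{\pi^2L}{2v_-(\ell-32)^2}\Big)\ge cL^{-1+\eta/3}.
\]
Here we used $v_-\ge(1-2\eta^2)(1+\eta)$ and $1/\ell=o(\eta^2)$. One such attempt takes time at most $2L$, so a block has room for at least $cL/n^2$ attempts. Hence a given block contains no passage with probability at most $\exp(-cL^{\eta/3}/n^2)=o(1/W)$, and the claim follows.

On these two events we construct an escape route. Choose a passage in each block, and let $\psi$ be constant outside the chosen passages, with $\psi(0)=L/2$. During the passage in a block which starts at time $s$, move $\psi$ at speed at most $v_-$ to $0$ if $\dist(B_s,L\Z)\ge L/4$, and to $L/2$ otherwise. During a passage, $B$ is at distance at least $16$ from all fences. The one fence in which the chosen door is closed is at distance at least $L/4$ from $B_s$. It therefore stays at distance at least $L/4-L/10>15$ from $B$ throughout this block and the next. The same holds for the initial choice of door. So $\psi$ is an escape route, and $P_{\rm esc}(T)=1-o(1)$.

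Proposition \ref{prop:low} now gives $\mix^\lambda\ge u^2W/n^7$. By \eqref{eq:fast} and \eqref{eq:loglog},
\[
\frac{\mix^\lambda}{\mix^1}\ge\frac{cW}{n^7L^2}=(\log\log|\Gamma|)^{1-o(1)} .\qquad\qed
\]

\subsection{Proof of part (b)}
Take $\Gamma$ and $S$ from part (a). Let $\Gamma':=\Gamma\times\Z_2$, let $\zeta$ generate the second factor, and put $S':=S\cup\{\zeta\}$ and $g:=b\zeta$.

Consider the LSRW with generators $S'$. Among its first $j$ steps, as $j\to\infty$, w.h.p.\ at least $j/2$ are lazy $S$-steps and at least one is a lazy $\zeta$-step. The latter makes the second coordinate uniform and independent of the first. By \eqref{eq:fast}, the mixing time is $O(L^2u^2)$.

For the generators $S'\cup\{g^{\pm1}\}$, the projection of the LSRW to $\Gamma$ is the walk with $\lambda=2$, with extra holding steps inserted. By Proposition \ref{prop:low} and the proof of part (a), w.h.p.\ some lamp is still the identity after $u^2W/n^7$ steps. So the mixing time is at least $u^2W/n^7$. \qed

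\section{Proof of Theorems \ref{thm:pre} and \ref{thm:cut}}

Now take $L:=2\lceil n/8\rceil$, and let the obstacle be the diagonal $\cK:=\{(x,x):x\in\R/L\Z\}$. Then $\dist((x,z),\cK)=\frac12\dist(x-z,L\Z)$. The player has to keep $B-\psi$ within an interval of length about $L$, and fails only when $B$ makes an unusually fast displacement. Put $T_\lambda:=u^2e^{\lambda L}$.

\begin{proposition}\label{prop:prof}
For every fixed $t>0$, uniformly in $\lambda\in[1/2,2]$,
\begin{equation}\label{eq:prof}
e^{-Ct}-o(1)\le d_\lambda(tT_\lambda)\le1-\tfrac45(1-e^{-ct})^2+o(1).
\end{equation}
\end{proposition}

\begin{proof}
Let $T:=te^{\lambda L}$. For large $n$ we have $T\le W/n^7$, and also $L^2=o(T)$. By Propositions \ref{prop:low} and \ref{prop:up}, it suffices to show that
\[
P_{\rm esc}(T)\ge e^{-Ct}-o(1)\qquad\text{and}\qquad P_{\rm fat}(T)\ge1-e^{-ct}-o(1).
\]
Note that $\delta L\le1$.

\medskip
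\emph{Escape routes.} Call a pair $s<s'$ a \emph{violation} if $|B_{s'}-B_s|>L-62+v_-(s'-s)$. If $[0,T]$ contains no violation, then
\[
\psi(s):=31+\sup_{s'\in[0,T]}\big(B_{s'}-v_-|s-s'|\big)
\]
is $v_-$-Lipschitz and satisfies $31\le\psi-B\le L-31$. Hence it is an escape route.

Put $\gamma:=(1-3\delta)\lambda$. Then $\Phi(\gamma)\le\gamma v_-$, so the processes $e^{\gamma(\pm B_s-v_-s)}$ are supermartingales. Therefore
\begin{equation}\label{eq:drift}
\PP\Big[\sup_{s\ge0}\big(|B_s|-v_-s\big)\ge x\Big]\le2e^{-\gamma x}\qquad(x\in\R).
\end{equation}
A violation with $s\in[i,i+1]$ forces
\[
\osc_{[i,i+1]}B+\sup_{s'\ge i+1}\big(|B_{s'}-B_{i+1}|-v_-(s'-i-1)\big)>L-62 .
\]
The two terms on the left are independent, and $\EE\exp(\gamma\osc_{[0,1]}B)\le C$ by Doob's inequality. By \eqref{eq:drift}, such a violation has probability at most $Ce^{-\gamma L}\le C_3e^{-\lambda L}$, for an absolute constant $C_3$.

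Divide $[0,T]$ into $N:=\lceil2C_3t\rceil$ equal parts. By independence, the probability that no part contains a violation is at least $(1-C_3t/N)^N-o(1)\ge e^{-2C_3t}-o(1)$. By \eqref{eq:drift} and time reversal, the probability that a violation straddles a given division point is at most $4e^{-\gamma(L/2-31)}=o(1)$. This proves the bound on $P_{\rm esc}$.

\medskip
\emph{Fatal intervals.} Put $V_s:=B_s-v_+s$. An \emph{attempt} runs $V$ until $V\le-1$, or $V\ge L$, or time $2L/\lambda$ has elapsed. It \emph{succeeds} if it ends with $V\ge L$.

The time interval of a successful attempt is fatal. Indeed, the oscillation of $B$ on it is at most $3L+5$. Moreover, for every $v_+$-Lipschitz $\psi$, the function $z+B-\psi$ increases by at least $L$ over the interval, and its jumps have size $1/u$. So it comes within $1$ of $L\Z$.

Let $\gamma=v_++O(u^{-2})$ now be the positive root of $\Phi(\gamma)=\gamma v_+$. Let $\tilde\PP$ be the law obtained by tilting by the martingale $e^{\gamma V_s}$. Under $\tilde\PP$, the process $V$ has stationary independent increments, with drift $v_++o(1)$ and bounded variance per unit time, and $e^{-\gamma V_s}$ is a martingale. Hence
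\[
\tilde\PP\big[\inf_sV_s\le-1\big]\le e^{-\gamma}\le e^{-1/3},\qquad\tilde\PP[V_{2L/\lambda}<L]=o(1).
\]
So an attempt succeeds with $\tilde\PP$-probability at least $c$. Its $\PP$-probability of success is therefore at least $ce^{-\gamma(L+1)}\ge ce^{-\lambda L}$.

Make successive attempts, each using the increments of $B$ after the end of the previous one. They are i.i.d. The duration of an attempt is at most $4L$, and by optional stopping its mean is at most $2/v_+\le4$. By Chebyshev's inequality, w.h.p.\ the first $\lfloor T/5\rfloor$ attempts are completed by time $T$. One of them succeeds with probability at least $1-e^{-ct}-o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:pre}}
Since $1-\frac45<\frac14$, the bounds \eqref{eq:prof} give $\mix^\lambda\asymp T_\lambda$. For fixed $\eps\le1/4$ and large $n$, they also give
\[
\mix^\lambda(\eps)\ge c\log(1/\eps)\,T_\lambda\qquad\text{and}\qquad\mix^\lambda(1-\eps)\le C\sqrt\eps\,T_\lambda .
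\]
Taking $\lambda=1$ proves the two inequalities of the theorem, and these rule out pre-cutoff.

The product condition follows from the sensitivity of the mixing time. All our walks have uniform stationary measure, and their Dirichlet forms agree up to constant factors. So by \eqref{eq:rel}, for every $\lambda\in[1/2,2]$,
\begin{equation}\label{eq:prod}
\rel^\lambda\le C\rel^{1/2}\le C\mix^{1/2}\le Cu^2e^{L/2}.
\end{equation}
The right side is $o(T_\lambda)$ whenever $\lambda\to1$. \qed

\subsection{Proof of Theorem \ref{thm:cut}}
Let $\lambda_\pm:=1\pm n^{-1/2}$, so that $T_{\lambda_-}=o(T_1)$ and $T_1=o(T_{\lambda_+})$. For the first assertion put $T':=(T_1T_{\lambda_+})^{1/2}$, and for the second put $T':=(T_1T_{\lambda_-})^{1/2}$.

For every large prime $p'\equiv1\pmod{20}$, Lubotzky, Phillips and Sarnak \cite{LPS} constructed a $6$-regular non-bipartite Ramanujan Cayley graph $G'$ of $\mathrm{PSL}_2(\F_{p'})$. Choose $p'$ so that $\log|G'|\asymp T'$. Lubetzky and Peres \cite{LP} proved that simple random walk on such graphs has cutoff at time $\frac32\log_5|G'|$. The lower bound is witnessed by a ball around the starting point: by comparison with the $6$-regular tree, after at most $(1-\eps)\frac32\log_5|G'|$ moves the walk is w.h.p.\ in a ball of size $o(|G'|)$.

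Consider the Cartesian product $\Cay(\Gamma,S)\times G'$, with weight $\lambda$ on $b^{\pm1}$. This is a bounded degree Cayley graph. Each step is a lazy step in one of the two factors. The number of steps in each factor and the number of moves in $G'$ are concentrated, and given the numbers of steps the two coordinates are independent.

If $T_\lambda=o(T')$, then the first coordinate is within $o(1)$ of uniform after $o(T')$ steps. So the product walk has cutoff, at a time of order $T'$. If $T'=o(T_\lambda)$, then the second coordinate is within $o(1)$ of uniform after $o(T_\lambda)$ steps. So the product walk satisfies \eqref{eq:prof} with different constants, the lower bound being witnessed by a trivial lamp as in Proposition \ref{prop:low}. In this case it has no pre-cutoff. In both cases the product condition holds, by \eqref{eq:prod} and the expansion of $G'$.

Passing from $\lambda=1$ to $\lambda=\lambda_+$ proves the first assertion. Passing from $\lambda=1$ to $\lambda=\lambda_-$, and then dividing all weights by $\lambda_-$, proves the second. \qed

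\section{Appendix}

\subsection{Proof of Lemma \ref{lem:exp}}\label{s:exp}
By Cheeger's inequality, a lazy $\Sigma$-step contracts the $\ell^2$ distance to the uniform measure by a factor of $1-\kappa$, where $\kappa>0$ is absolute. Multiplication by a fixed permutation preserves this distance. After $m$ steps the total variation distance is therefore at most $\sqrt{|F|!}\,(1-\kappa)^m$, which proves (i).

For (ii) we use the theorem of Shalom and Vaserstein that the group $\EL_3(\Z[t])$ has Kazhdan's property (T). A proof for all finitely generated unital rings is given in \cite[Theorem 1.1]{EJ}. This group is generated by the $24$ matrices $e_{ij}(\pm1)$ and $e_{ij}(\pm t)$. Thus there is an absolute $\kappa>0$ such that the lazy average over these generators has norm at most $1-\kappa$ in every unitary representation without nonzero invariant vectors.

By Lagrange interpolation, $t\mapsto\iota$ defines a surjective ring homomorphism $\Z[t]\to\F_p^Z$. It induces a surjection $\EL_3(\Z[t])\to\EL_3(\F_p^Z)=A^Z$, which takes the $24$ generators to the lamp generators.

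Under the conditioning in (ii), $f$ is a product of independent random elements, one for each lamp step. The $i$-th of them is a lazy step in $A^{Z_i}$, where $Z_i$ is the set of particles which are then in $Z$. Let $\rho=\bigotimes_\omega\rho_\omega$ be a nontrivial irreducible representation of $A^\Omega$, and choose $\omega_0$ with $\rho_{\omega_0}$ nontrivial. Whenever $\omega_0\in Z_i$, the restriction of $\rho$ to $A^{Z_i}$ has no nonzero invariant vector. So if every particle lies in at least $m$ of the sets $Z_i$, then $\|\EE\rho(f)\|_{\rm op}\le(1-\kappa)^m$.

By the Cauchy--Schwarz inequality and Plancherel's formula, the squared total variation distance of $f$ from uniform is at most
\[
\sum_{\rho\ne1}(\dim\rho)^2\,\|\EE\rho(f)\|_{\rm op}^2\le|A|^{|\Omega|}(1-\kappa)^{2m}.
\]
Since $|A|\le(2|\Omega|)^8$, part (ii) follows. \qed

\subsection{Proof of Lemma \ref{lem:reg}}\label{s:reg}
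Lamp steps occur at rate $48u^2$. So (R1) follows from \eqref{eq:gauss}, a Poisson tail bound, and a union bound over $O(Wn^2)$ intervals.

For $r\in\Z_k$, let $\Lambda_r(t)$ be $k$ times the amount of time in $[0,t]$ during which $r$ is active. The walk $X\bmod k$ has spectral gap at least $cu^2/k^2$. Hence $\phi_s:=k\mathbf 1\{r\text{ is active at time }s\}-1$ satisfies $|\EE\phi_s\phi_t|\le k^2e^{-cu^2|t-s|/k^2}$, and
\[
\EE\big(\Lambda_r(i+1)-\Lambda_r(i)-1\big)^2\le Ck^4/u^2 .
\]
As $u\ge2^W$, w.h.p.\ all $kW$ of these increments are within $\delta/4$ of $1$. Condition on such a trajectory of $X$, fix $r$, and measure time by $\Lambda_r$. By \eqref{eq:par}, $u^2/k=Rw^2/8$. So $Y^r$ is now a walk on $\Z_w$ which jumps to each neighbor at rate $\lambda Rw^2/8$. The swap steps at which $r$ is active form an independent Poisson process of rate $Rw^2/4$. Starting at distances $d_1,d_2$ from the endpoints of an interval, $Y^r$ reaches an endpoint after mean time
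\begin{equation}\label{eq:exit}
\frac{4d_1d_2}{\lambda Rw^2}.
\end{equation}

We use the following renewal estimate. Consider a sequence of epochs following the start of a window. Suppose that each waiting time, given the past, exceeds $t$ with probability at most $Ce^{-cRt}$. Suppose also that from the third on the waiting times are i.i.d., with mean within a factor $1\pm\delta/10$ of $1/(\lambda R)$. By Bernstein's inequality, the sum of the first $(1\pm\delta)\lambda R+O(1)$ waiting times is within $\delta/2$ of $1\pm\delta$, except with probability $Ce^{-c\delta^2R}=Ce^{-cn^2}$. Outside this exceptional event,
\begin{equation}\label{eq:count}
(1-\delta)\lambda R\le\#\{\text{epochs in the window}\}\le(1+\delta)\lambda R-1 .
\end{equation}
In both applications below, the mean time to the next epoch is $O(1/R)$ from every state. The required tail bound then follows from the Markov property.

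For (R3), let the epochs be the beginnings of the runs of a given track. Between two epochs, $Y^r$ first travels to the antipodal site, which takes mean time $1/(\lambda R)$ by \eqref{eq:exit}. It then has to be at that site during a swap step. Such coincidences form a renewal process of intensity $Rw/4$, so this takes mean time $4/(Rw)$. By \eqref{eq:count}, a given track fails to be punctual with probability at most $CWe^{-cn^2}=o(1)$. Markov's inequality gives (R3).

For (R2), cover $\Z_w$ by $100n$ closed arcs of length $\delta w/100$. For such an arc $I$, let the epochs be the successive alternating visits of $Y^r$ to $I$ and to $I+w/2$. From the third on, the waiting times are i.i.d., and by \eqref{eq:exit} their mean is $(1-\delta/50)/(\lambda R)$. If $-\theta\in I$, then an epoch occurs between the beginnings of any two consecutive runs of the track $(r,\theta)$ in the window. So \eqref{eq:count} for $I$ gives (R2) in this window for all such $\theta$ at once. There are $100nkW=e^{O(n)}$ choices of $I$, $r$ and the window, and a union bound completes the proof. \qed

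\subsection{Proof of Fact \ref{fact:ball}}\label{s:ball}
Put $\Lambda:=2u^2(1-\cos(\pi/(\ell u)))$, so that $(1-\eps)\pi^2/\ell^2\le\Lambda\le\pi^2/\ell^2$. The process $e^{\Lambda t}\cos(\pi(x+B_t)/\ell)$ is a martingale.

For (i), stop it at time $s$ or when $|x+B_t|\ge\ell/2$, whichever comes first. In the second case its value is nonpositive, while its initial value is at least $1/2$. This gives (i).

For (ii), stop it instead at time $s$ or when $|x+B_t|>(1-\eps)\ell/2$. It then stays nonnegative, and before the exit the cosine is at least $c\eps$. Hence
\begin{equation}\label{eq:conf}
\PP\big[\,|x+B_t|\le(1-\eps)\ell/2\text{ for all }t\le s\big]\le C\eps^{-1}e^{-(1-\eps)\pi^2s/\ell^2}.
\end{equation}
If $\osc_{[0,s]}B\le\ell$, then $B$ stays in one of $O(1/\eps)$ fixed intervals of length $(1+\eps)\ell$. Apply \eqref{eq:conf} to each of them, with $(1+3\eps)\ell$ in place of $\ell$, and use $(1-\eps)(1+3\eps)^{-2}\ge1-7\eps$. \qed

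\end{document}
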